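\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\avg}[1]{\langle #1\rangle}

\title{Sup-convolution and numerical criteria for complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize by intersection numbers the classes on a compact K\"ahler manifold that contain a $k$-positive form, and we prove Sz\'ekelyhidi's conjecture on the solvability of Hessian quotient equations. Neither projectivity nor uniformity of the inequalities is assumed. We also show that, for a class on the boundary, the subvarieties where the inequalities degenerate fill out an analytic set, and that positivity fails only there. The proofs use sup-convolution to smooth singular potentials.
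\end{abstract}

\maketitle

\section{Introduction}

The K\"ahler cone of a compact K\"ahler manifold is well understood. Let $(X,\omega)$ be compact, connected and K\"ahler, of dimension $n$, and let $\theta$ be a smooth closed real $(1,1)$-form. Demailly and P\u{a}un \cite{DP} proved that $[\theta]$ contains a K\"ahler form if and only if $\int_V\theta^j\wedge\omega^{\dim V-j}>0$ for every subvariety $V$ and every $1\le j\le\dim V$. Here and below, subvarieties are closed and irreducible, and $X$ is one of them. Together with Yau's theorem, this decides in which classes the complex Monge-Amp\`ere equation can be solved.

For Hessian equations the analytic half of this picture is known. A form $\chi$ is \emph{$k$-positive} if $\chi^j\wedge\omega^{n-j}>0$ for $1\le j\le k$. If $[\theta]$ contains one such form, then for every smooth $f>0$ with the right integral the equation
\begin{equation}\label{hess}
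\chi^k\wedge\omega^{n-k}=f\omega^n
\end{equation}
has a $k$-positive solution $\chi\in[\theta]$, see \cite{DK}, \cite{Sz}. Next let $1\le l<k\le n$, let $\theta$ be $k$-positive, and consider the Hessian quotient equation
\begin{equation}\label{quot}
\chi^l\wedge\omega^{n-l}=c\,\chi^k\wedge\omega^{n-k},\qquad c=\frac{\int_X\theta^l\wedge\omega^{n-l}}{\int_X\theta^k\wedge\omega^{n-k}}.
\end{equation}
Sz\'ekelyhidi \cite{Sz} proved that it has a $k$-positive solution in $[\theta]$ if this class contains a $k$-positive $\chi$ with
\begin{equation}\label{cone}
kc\,\chi^{k-1}\wedge\omega^{n-k}-l\,\chi^{l-1}\wedge\omega^{n-l}>0.
\end{equation}
He conjectured that this hypothesis is equivalent to a family of inequalities between intersection numbers. Murakami \cite{Mu} proposed the analogous conjecture for the existence of a $k$-positive form.

When $k=n$ these questions are settled. For the $J$-equation ($l=n-1$), where the conjecture goes back to \cite{LS}, G. Chen \cite{Ch} proved a version with uniform inequalities and Song \cite{So} removed the uniformity. Other values of $l$ were treated by Datar and Pingali \cite{DaP} on projective manifolds and by Fang and Ma \cite{FM} on K\"ahler manifolds. These proofs, like that of \cite{DP}, have two ingredients:
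\begin{enumerate}
\item (Singular solution)\\ A class on the boundary of the relevant cone, with enough volume, contains a current that satisfies the pointwise inequality with a margin.
\item (Smoothing)\\ The current can be smoothed away from an upper level set of its Lelong numbers. This set is analytic by Siu's theorem, and is handled by induction on dimension.
\end{enumerate}
Ingredient (2) needs a current that is bounded below by a smooth form. For $k<n$ the pointwise inequality gives no such bound. Potentials can have poles like $-|z|^{2-2n/k}$, and Siu's theorem does not apply to them.

The purpose of this paper is to prove both conjectures for all $k$. We treat them together, in the following setting. Let $\sigma_j$ be the elementary symmetric polynomials, with $\sigma_0=1$, and $\sigma_j=0$ if $j<0$ or $j$ exceeds the number of variables. Let $\Gamma_d=\{\sigma_1>0,\dots,\sigma_d>0\}$. Fix $1\le k\le n$ and constants $a_0,\dots,a_{k-1}\ge0$. For every integer $s\le n$ put
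\begin{equation}\label{PK}
P_s=\sigma_{k-s}-\sum_{j=0}^{k-1}a_j\sigma_{j-s},\qquad
\cK_s=\begin{cases}\{\lambda\in\Gamma_{k-s}\subset\R^{n-s}:P_s(\lambda)>0\},& s<k,\\ \R^{n-s},& s\ge k.\end{cases}
\end{equation}
Equation (\ref{hess}) corresponds to $a_j\equiv0$, and (\ref{quot}) to the case where only $a_l$ is nonzero. We write $\lambda[\beta,g]$ for the eigenvalues of a real $(1,1)$-form $\beta$ with respect to a metric $g$, and $\beta\in\cS(g)$ for $\lambda[\beta,g]\in\cS$. For a subvariety $V$ of codimension $s<k$, put
\begin{equation*}
I_V(\theta)=\int_{V_{\rm reg}}P_s\big(\lambda[\theta|_V,\omega|_V]\big)\,\omega^{n-s}.
\end{equation*}
This is an intersection number, because $\sigma_j(\lambda[\beta,g])g^p=\binom pj\beta^j\wedge g^{p-j}$ in dimension $p$. We call $[\theta]$ \emph{nef} if $[\theta+t\omega]$ contains a form in $\cK_0(\omega)$ for every $t>0$. In that case all $I_V(\theta)\ge0$, and we call $V$ \emph{null} if $I_V(\theta)=0$.

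Our first step is to produce a singular solution that is bounded below, although $\cK_0$ is not.

\begin{prop}
(Proposition \ref{current}) Let $\chi\in\cK_0(\omega)$ be closed, and let $\eps>0$ satisfy $I_X(\chi)>\eps\frac{d}{dt}\big|_{t=0}I_X(\chi+t\omega)$. Then there are $\Lambda\ge 0$ and a quasi-plurisubharmonic function $u$ such that the eigenvalues of $\chi-\eps\omega+\ddb u$ lie in $\overline{\cK_0}\cap[-\Lambda,\infty)^n$ in the viscosity sense.
\end{prop}

To prove it we append $n-k$ large constant eigenvalues to the Hessian. This replaces $P_0$ by a nearby polynomial of degree $n$, whose positivity region is bounded below. The constant $\Lambda$ depends on $\chi$, but the margin $\eps$ depends only on its class. The passage from an equation to a current follows the duality argument of Lamari \cite{La}, Chiose \cite{Chi} and Popovici \cite{Po}.

The second step uses the idea of Cheng and Xu \cite{CX}, who regularized solutions of Hessian equations by sup-convolution. They transfer test functions between nearby points by a holomorphic map whose differential is an isometry, so that any condition on eigenvalues is preserved up to a curvature error. We take
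\begin{equation}\label{supc}
u_\delta(x)=\max_{y}\Big(u(y)-c\log\Big(1+\frac{\min(d(x,y),r_0)^2}{\delta^2}\Big)\Big),
\end{equation}
where $c$ and $r_0$ are small. A logarithmic penalty was used by Chu and Liu \cite{CL} to avoid the curvature assumption of \cite{CX} in a gradient estimate. In our situation it gives the following.

\begin{prop}
(Theorem \ref{reg}) With an arbitrarily small loss in the eigenvalues, a function $u$ as above can be replaced by smooth functions on large compact subsets of the complement of a fixed analytic set. These functions can be glued to any potential given near that set.
\end{prop}

Comparing heights of order $\log\delta$ in order to glue is an idea of \cite{BK} and \cite{Ch}. We apply the two propositions on resolutions of subvarieties, and argue by induction on dimension as in \cite{DP} and \cite{So}. The outcome is:

\begin{thm}\label{main}
Let $[\theta]$ be nef. Then the union $Z$ of the null subvarieties is an analytic subset of $X$, and there is $\eps>0$ with the following properties.
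\begin{enumerate}
\item For every $t>0$ and every compact $K\subset X\setminus Z$ there is a smooth $\chi\in[\theta]$ with $\chi+t\omega\in\cK_0(\omega)$ on $X$ and $\chi-\eps\omega\in\cK_0(\omega)$ on $K$.
\item $I_V(\theta)\ge\eps^{k-s}\int_V\omega^{n-s}$ for every subvariety $V\not\subset Z$ of codimension $s<k$.
\end{enumerate}
Consequently, an arbitrary class $[\theta]$ contains a form in $\cK_0(\omega)$ if and only if $I_V(\theta+t\omega)>0$ for all $t\ge0$ and all $V$ of codimension less than $k$.
\end{thm}

For the Hessian equation this reads:

\begin{cor}\label{kpos}
The class $[\theta]$ contains a $k$-positive form if and only if
\begin{equation*}
\int_V\theta^j\wedge\omega^{\dim V-j}>0\quad\text{for all subvarieties $V$ and all }1\le j\le k-\operatorname{codim}V.
\end{equation*}
In particular, the solvability of (\ref{hess}) in $[\theta]$ depends on $\omega$ only through its class.
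\end{cor}

In the quotient case $I_X(\theta)=0$, and one more argument is needed. It proves Sz\'ekelyhidi's conjecture.

\begin{thm}\label{szek}
Let $\theta$ be $k$-positive and $1\le l<k\le n$. Equation (\ref{quot}) has a smooth $k$-positive solution in $[\theta]$ if and only if every subvariety $V$ of codimension $s$, $1\le s\le l$, satisfies
\begin{equation}\label{num}
\int_V\Big(c\,\frac{k!}{(k-s)!}\,\theta^{k-s}\wedge\omega^{n-k}-\frac{l!}{(l-s)!}\,\theta^{l-s}\wedge\omega^{n-l}\Big)>0.
\end{equation}
\end{thm}

For $k<n$, Murakami \cite{Mu} verified both conjectures under Calabi symmetry, and his own conjecture for semiample classes. To our knowledge, the closest general result is the preprint of Chen, Nie and Xu \cite{CNX}. It concerns projective manifolds, and for equations of degree less than $n$ it assumes uniform inequalities. We do not use it. For $k=n$ and $a_j\equiv0$, the statement about $Z$ goes back to Collins and Tosatti \cite{CT}. They also obtain a single K\"ahler current that is smooth off $Z$, and we do not claim the analogue of that here.

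Section 2 contains the smoothing and gluing results. In Section 3 we construct the singular solutions and prove the theorems above.

\section{Smoothing and gluing using sup-convolution}

In this section $(Y,g)$ is a compact connected K\"ahler manifold of dimension $p$. We list eigenvalues in decreasing order, compare vectors componentwise, and write $\lambda+t$ for $\lambda+t(1,\dots,1)$.

We call a nonempty set $\cS\subset\R^p$ \emph{monotone} if it is convex, symmetric, and stable under adding vectors with nonnegative entries. Then $\cS(g)$ is convex, by the Schur-Horn theorem, and is stable under adding semipositive forms. If $\cS$ is also open, then $\overline{\cS}+t\subset\cS$ for $t>0$. The main result of the section is:

\begin{thm}\label{reg}
Let $\cS\subset[-\Lambda,\infty)^p$ be closed and monotone, and let $\gamma$ be a smooth real $(1,1)$-form. Let $u\not\equiv-\infty$ be quasi-plurisubharmonic, with $\gamma+\ddb u\in\cS(g)$ in the viscosity sense. For every $\tau>0$ there is a proper analytic subset $E\subset Y$ with the following property. For every compact $F\subset Y\setminus E$ and every $N>0$ there are an open set $G\supset F$ and $w\in C^\infty(G)$ such that
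\begin{enumerate}
\item $\gamma+\tau g+\ddb w\in\cS(g)$ on $G$;
\item $w\ge0$ on $F$, and $\{w\ge-N\}$ is a compact subset of $G$.
\end{enumerate}
\end{thm}

The viscosity condition has its usual meaning.

\begin{defn}
For an upper semicontinuous $u$, we say that $\gamma+\ddb u\in\cS(g)$ in the viscosity sense if $(\gamma+\ddb\phi)(x)\in\cS(g)$ whenever a $C^2$ function $\phi$ satisfies $\phi\ge u$ near $x$ and $\phi(x)=u(x)$.
\end{defn}

We may assume $u\le0$. Define $u_\delta$ by (\ref{supc}), with $0<\delta<1$. It is finite and Lipschitz. We first estimate its Hessian, by the method of \cite[Section 2]{CX}.

\begin{lem}\label{hessloss}
There are constants $C_1=C_1(Y,g)$ and $C_2=C_2(Y,g,\gamma)$ such that, for all small $r_0$ and all $c>0$, $\delta\in(0,1)$,
\begin{equation*}
\gamma+(C_1c+C_2r_0)g+\ddb u_\delta\in\cS(g)
\end{equation*}
in the viscosity sense on the open set $\{u_\delta>2c\log(\delta/r_0)\}$.
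\end{lem}
\begin{proof}
Let $\phi$ touch $u_\delta$ from above at a point $x_0$ of this set, and let $y_0$ attain the maximum in (\ref{supc}). Since $u\le0$, we have $d_0:=d(x_0,y_0)<r_0$. For $r_0$ small, both points lie well inside a chart from a fixed finite atlas. In that chart choose a complex matrix $A$ with $|A-I|\le Cd_0$ that maps $g(x_0)$ isometrically to $g(y_0)$. Put
\begin{equation*}
\Phi(x)=y_0+A(x-x_0),\qquad q(x)=d(x,\Phi(x))^2.
\end{equation*}
The function $Q(x,v)=d(x,x+v)^2$ is smooth for small $v$ and vanishes to second order at $v=0$. Hence $Q_{xx}=O(|v|^2)$, $Q_{xv}=O(|v|)$ and $Q_{vv}=O(1)$. Now $q(x)=Q(x,v(x))$, where $v=\Phi(x)-x$ is affine, and both $v(x_0)$ and $dv$ are $O(d_0)$. Therefore $\ddb q\le C_1d_0^2\,g$ at $x_0$, and at that point
\begin{equation*}
\ddb\log(\delta^2+q)\le\frac{\ddb q}{\delta^2+d_0^2}\le C_1g.
\end{equation*}
By (\ref{supc}), $u\circ\Phi\le\phi+c\log(1+q/\delta^2)$ near $x_0$, with equality at $x_0$. Composing with $\Phi^{-1}$ gives a test function for $u$ at $y_0$. Since $\Phi$ is holomorphic and $\Phi^*g=g$ at $x_0$, we obtain
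\begin{equation*}
\Phi^*\gamma+\ddb\phi+c\,\ddb\log(\delta^2+q)\in\cS(g)\quad\text{at }x_0.
\end{equation*}
Finally $\Phi^*\gamma\le\gamma+C_2r_0g$ at $x_0$.
\end{proof}

Next we locate the set where this lemma applies. Let $\nu(u,x)=\lim_{r\to0}(\sup_{B_r(x)}u)/\log r$ be the Lelong number. By Siu's theorem \cite{Siu}, $E_c=\{\nu(u,\cdot)\ge c\}$ is a proper analytic subset of $Y$.

\begin{lem}\label{lower}
For every compact $F\subset Y\setminus E_c$ there is $C$, independent of $\delta$, such that $u_\delta\ge c\log\delta-C$ on $F$.
\end{lem}
\begin{proof}
Fix $x_0\in F$ and a chart in which $v=u+C|z|^2$ is plurisubharmonic. The supremum $v^r(x)$ of $v$ over the Euclidean ball of radius $r$ about $x$ is continuous in $x$, and is convex and nondecreasing in $\log r$. Since $\nu(u,x_0)<c$, there is $r_1$ with $v^{2r_1}(x_0)-v^{r_1}(x_0)<c\log2$. The same holds for $x$ near $x_0$. Convexity then gives $v^r(x)\ge v^{r_1}(x)+c\log(r/r_1)$ for $r\le r_1$. By compactness, $\sup_{B_\delta(x)}u\ge c\log\delta-C$ on $F$. It remains to note that $u_\delta(x)\ge\sup_{B_\delta(x)}u-c\log2$.
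\end{proof}

To pass from continuous to smooth functions we use Richberg's method \cite{Ri}. Recall the regularized maximum $M_\sigma$ of finitely many variables \cite[Lemma I.5.18]{De}. It is smooth, lies between $\max$ and $\max+\sigma$, and a variable lying $2\sigma$ below the maximum can be omitted. The form $\ddb M_\sigma(v_1,v_2,\dots)$ dominates a convex combination of the forms $\ddb v_j$.

We also describe $\cS(g)$ by linear inequalities. For a positive definite $(p-1,p-1)$-form $\Omega$ at a point, let
\begin{equation}\label{support}
H(\Omega)=\inf\{\beta\wedge\Omega/g^p:\beta\in\cS(g)\}\ \ge-\Lambda\,g\wedge\Omega/g^p.
\end{equation}
This function is concave, homogeneous of degree one, and continuous in $\Omega$ and in the base point. We have $\beta\in\cS(g)$ if and only if $\beta\wedge\Omega/g^p\ge H(\Omega)$ for all $\Omega>0$. Indeed, a form that strictly separates $\beta$ from $\cS(g)$ is semipositive by monotonicity. It still separates after a small multiple of $g^{p-1}$ is added, because $\cS$ is bounded below.

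\begin{lem}\label{rich}
Let $w_0$ be continuous on an open set $G_0$, with $\gamma+\ddb w_0\in\cS(g)$ in the viscosity sense. For $G\Subset G_0$ and $\tau>0$ there is $w\in C^\infty(G)$ with $|w-w_0|<1$ and $\gamma+\tau g+\ddb w\in\cS(g)$.
\end{lem}
\begin{proof}
On a small coordinate ball let $g_0,\gamma_0$ be the constant forms that agree with $g,\gamma$ at the center. By Lemma \ref{metric}(2) below, if the ball is small enough, then $\gamma_0+\frac\tau4g_0+\ddb w_0\in\cS(g_0)$ in the viscosity sense. By (\ref{support}), this is a family of linear elliptic inequalities with constant coefficients. They hold as distributions \cite[Section 3.2]{Ho}, and hence for the convolutions of $w_0$. Using Lemma \ref{metric}(2) again, these convolutions satisfy the condition with $\gamma+\frac\tau2g$ and the metric $g$.

Cover $\overline G$ by finitely many balls $B_j\Subset B_j'$, with $B_j'$ relatively compact in a ball as above. Choose $\zeta_j\in C_c^\infty(B_j')$ with $0\le\zeta_j\le1$ and $\zeta_j=1$ on $B_j$. Choose $0<\sigma\le\frac12$ with $\sigma\ddb\zeta_j\ge-\frac\tau2g$, and convolutions $w_j$ with $|w_j-w_0|<\sigma/4$ on $B_j'$. Let $w(x)$ be the regularized maximum $M_{\sigma/8}$ of the numbers $w_j(x)+\sigma\zeta_j(x)$ with $x\in B_j'$. Near $\partial B_j'$ the $j$th term lies at least $\sigma/2$ below the maximum, so $w$ is smooth. The convexity of $\cS(g)$ gives the conclusion.
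\end{proof}

The proof relied on the following lemma, in which the lower bound on $\cS$ is essential.

\begin{lem}\label{metric}
Let $g,g'$ be Hermitian metrics on a vector space.
\begin{enumerate}
\item If $g'\le g$ and $\beta+\Lambda g\ge0$, then $\lambda[\beta+\Lambda(g-g'),g']\ge\lambda[\beta,g]$.
\item There is $C=C(\cS,\Lambda)$ such that if $(1+\eta)^{-1}g\le g'\le(1+\eta)g$ and $\beta\in\cS(g)$, then $\beta+C\eta g'\in\cS(g')$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the min-max principle applied to the semipositive form $\beta+\Lambda g$. In (2), with $\lambda=\lambda[\beta,g]$, the same principle gives
\begin{equation*}
\lambda[\beta+\Lambda(g-g'),g']\ge\frac{\lambda+\Lambda}{1+\eta}-\Lambda=\frac{\lambda-\eta\Lambda}{1+\eta}.
\end{equation*}
Choose $B\ge0$ with $(B,\dots,B)\in\cS$. Then $(\lambda+\eta B)/(1+\eta)\in\cS$ by convexity, so $C=B+2\Lambda$ works.
\end{proof}

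\begin{proof}
(of Theorem \ref{reg}) Choose $c$ and $r_0$ with $C_1c+C_2r_0\le\tau/2$, and put $E=E_c$. Given $F$, take $C$ from Lemma \ref{lower} and set $w_0=u_\delta-c\log\delta+C+1$, so that $w_0\ge1$ on $F$. Lemma \ref{hessloss} applies where $w_0>c\log\delta-2c\log r_0+C+1$. For small $\delta$ this set contains $\{w_0\ge-N-2\}$. Apply Lemma \ref{rich}, with loss $\tau/2$, on $G=\{w_0>-N-2\}$. The resulting $w$ is nonnegative on $F$. The set $\{w\ge-N\}$ is closed in the compact set $\{w_0\ge-N-1\}\subset G$.
\end{proof}

We now put this in a form suited to subvarieties of $X$. Forms on $X$ are restricted to $V_{\rm reg}$ without change of notation.

\begin{defn}\label{posdef}
Let $V\subset X$ be a subvariety of codimension $s$, let $W\subsetneq V$ be an analytic set containing $V_{\rm sing}$, and let $\cC\subset\R^{n-s}$ be open and monotone. A form $\beta$ is \emph{$\cC$-positive on $(V,W)$} if the following holds. For every compact $F\subset V\setminus W$ and $N>0$ there are an open set $G$ with $F\subset G\subset V\setminus W$ and $w\in C^\infty(G)$ such that $\beta+\ddb w\in\cC(\omega)$ on $G$, $w\ge0$ on $F$, and $\{w\ge-N\}$ is compact.
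\end{defn}

\begin{lem}\label{glue}
Let $\beta$ be $\cC$-positive on $(V,W)$, let $\psi\in C^\infty(X)$, and let $U$ be an open neighborhood of $W$. There is $\varphi\in C^\infty(V\setminus W)$, equal to $\psi$ outside a compact subset, such that for $x\in V\setminus W$:
\begin{enumerate}
\item if $x\notin U$, then $\beta+\ddb\varphi\in\cC(\omega)$ at $x$;
\item if $\beta'\ge\beta$ and $\beta'+\ddb\psi\in\cC(\omega)$ at $x$, then $\beta'+\ddb\varphi\in\cC(\omega)$ at $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $F=V\setminus U$ and $N=\operatorname{osc}\psi+4$, and put $v=w+\sup\psi+2$. Then $v\ge\psi+2$ on $F$, and $v<\psi-2$ where $w<-N$. Let $\varphi=M_{1/2}(v,\psi)$ on $G$ and $\varphi=\psi$ elsewhere.
\end{proof}

For an analytic set $W\subsetneq X$ we fix a function $\rho_W\le0$ that is smooth off $W$, tends to $-\infty$ along $W$, and satisfies $\ddb\rho_W\ge-\omega$, see \cite[Lemma 2.1]{DP}. We take $\rho_\emptyset=0$.

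\section{Singular solutions of Hessian equations}

We begin with the algebra of the sets (\ref{PK}). We use the following standard facts \cite{CNS}, \cite{Sp}. The cone $\Gamma_d$ is open and monotone, $\sigma_d$ vanishes on its boundary, and deleting a coordinate maps it into $\Gamma_{d-1}$. For $0\le j<d$, the function $(\sigma_d/\sigma_j)^{1/(d-j)}$ is concave on $\Gamma_d$ and has positive partial derivatives.

\begin{lem}\label{alg}
Let $s<k$, possibly negative.
\begin{enumerate}
\item $\cK_s$ is open and monotone, $\log P_s$ is concave on it, and $P_s=0$ on its boundary.
\item Deleting a coordinate maps $\cK_s$ into $\cK_{s+1}$. On $\cK_s$ the first partial derivatives of $P_s$ are positive and all higher ones are nonnegative.
\item If $\mu\in\cK_{s+1}$, then $(\mu,t)\in\cK_s$ for all large $t$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $d=k-s$ and $Q=\sum_ja_j\sigma_{j-s}/\sigma_d$. This function is convex and nonincreasing in each variable on $\Gamma_d$. We have $\cK_s=\{Q<1\}$ and $\log P_s=\log\sigma_d+\log(1-Q)$. On $\partial\cK_s\cap\partial\Gamma_d$ we have $0\le P_s\le\sigma_d=0$. This proves (1), and shows that $\partial_iP_s>0$ on $\cK_s$. Next, $P_s(\mu,t)=P_s(\mu)+tP_{s+1}(\mu)$. So $\partial_iP_s(\lambda)$ is the value of $P_{s+1}$ at $\lambda$ with the $i$th coordinate deleted. Since $P_k=1$ and $P_s$ is affine in each variable, (2) follows by iteration. For (3), apply the same expansion in $t$ to $P_s$ and to $\sigma_1,\dots,\sigma_d$.
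\end{proof}

Let $T$ be a subspace of codimension $s$ in a tangent space of $X$. By interlacing of eigenvalues and Lemma \ref{alg}(2),
\begin{equation}\label{restr}
\beta\in\cK_0(\omega)\ \Longrightarrow\ \beta|_T\in\cK_s(\omega|_T).
\end{equation}
In particular $I_V(\theta)\ge0$ if $[\theta]$ is nef. Conversely, if $\xi\ge0$ is a $(1,1)$-form with kernel $T$, then
\begin{equation}\label{ext}
\beta|_T\in\cK_s(\omega|_T)\ \Longrightarrow\ \beta+A\xi\in\cK_0(\omega)\ \text{ for all large }A.
\end{equation}
Indeed, $s$ eigenvalues of $\beta+A\xi$ tend to $+\infty$ and the others tend to those of $\beta|_T$, so Lemma \ref{alg}(3) applies.

Now we append the extra eigenvalues. Fix $0\le s<k$, and put $p=n-s$ and $r=n-k$. For $L\ge1$ define, with $r$ copies of $L$,
\begin{equation*}
\begin{split}
\cK^L&=\{\lambda\in\R^p:(\lambda,L,\dots,L)\in\cK_{s-r}\},\\
P^L(\lambda)&=L^{-r}P_{s-r}(\lambda,L,\dots,L)=P_s(\lambda)+\sum_{j=1}^r\binom rjL^{-j}P_{s-j}(\lambda).
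\end{split}
\end{equation*}
When $\cK^L$ is nonempty, the assertions of Lemma \ref{alg} on monotonicity, concavity, boundary values and signs of derivatives hold for $(\cK^L,P^L)$. We write $D=\sum_{i=1}^p\partial/\partial\lambda_i$.

\begin{lem}\label{stab}
\begin{enumerate}
\item $\cK^L\subset\cK_s\cap(-rL,\infty)^p$.
\item Every compact subset of $\cK_s$ lies in $\cK^L$ for all large $L$.
\item If $\lambda\in\cK^L$, then $\lambda-P^L(\lambda)/DP^L(\lambda)\in\overline{\cK^L}$.
\end{enumerate}
\end{lem}
\begin{proof}
Deleting the copies of $L$ gives $\lambda\in\cK_s$. Deleting instead all entries of $\lambda$ except $\lambda_i$ gives $(\lambda_i,L,\dots,L)\in\cK_{k-1}\subset\Gamma_1$. This proves (1). Part (2) follows from Lemma \ref{alg}(3), openness and monotonicity. For (3), the function $t\mapsto P^L(\lambda-t)$ is convex while $\lambda-t\in\cK^L$, so it is at least $P^L(\lambda)-tDP^L(\lambda)$ there. It vanishes when $\lambda-t$ reaches the boundary.
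\end{proof}

Let $(Y,g)$ again be compact, connected and K\"ahler of dimension $p$. We write $\chi_\varphi=\chi+\ddb\varphi$ and $\lambda[\chi]=\lambda[\chi,g]$, and $\avg{\cdot}$ for the mean value with respect to $g^p$. We need to prescribe $P^L$, and it is enough to do so up to a small shift of the eigenvalues.

\begin{lem}\label{pde}
Let $\chi\in\cK^L(g)$ be a smooth form, not necessarily closed. For every smooth $f>0$ and every $\tau>0$ there are smooth functions $\varphi,e$ and a constant $\kappa>0$ such that
\begin{equation*}
0\le e\le\tau,\qquad\lambda[\chi_\varphi]+e\in\cK^L,\qquad P^L(\lambda[\chi_\varphi]+e)=\kappa f.
\end{equation*}
\end{lem}
\begin{proof}
If $p=1$ this is the Poisson equation, and we take $e=0$. Let $p\ge2$, and let $\sigma>0$ be small. For $\lambda\in\R^p$ there is a unique $y>0$ with
\begin{equation*}
\lambda+\sigma y\in\cK^L,\qquad y\,P^L(\lambda+\sigma y)=1,
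\end{equation*}
because the product increases strictly from $0$ to $\infty$ on the interval of allowed $y$. Put $\cF(\lambda)=-y$. By the implicit function theorem, $\cF$ is smooth, symmetric and has positive partial derivatives. It is concave, since its hypograph is given by $\log y+\log P^L(\lambda+\sigma y)\ge0$.

On $\cK^L$ we have $-1/P^L\le\cF<0$. Hence $\cF(\lambda)\to0$ when one entry of a given $\lambda\in\cK^L$ is increased to $+\infty$, and also when all entries tend to $+\infty$. By Lemma \ref{stab}(1), $\cF(\lambda)\le-1/\sigma$ if some $\lambda_i\le-rL-1$. Replace $\chi$ by $\chi+(rL+1)g$ and translate $\cF$ accordingly. Then Theorem \ref{szest} below applies, with $\Gamma$ the positive orthant, to every smooth right hand side with values in $(-1/\sigma,0)$.

Let $y_0=-\cF(\lambda[\chi])\le1/P^L(\lambda[\chi])$. For $0\le t\le1$ consider
\begin{equation*}
\cF(\lambda[\chi_\varphi])=-y_t,\qquad y_t=B\,y_0^{1-t}f^{-t},\qquad\avg{\varphi}=0,
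\end{equation*}
with unknowns $\varphi$ and $B>0$. At $t=0$ the solution is $(0,1)$. Evaluating at the extreme points of $\varphi$ gives $\min(y_0f)^t\le B\le\max(y_0f)^t$. So $y_t$ has a positive lower bound, and an upper bound $C$ independent of $\sigma$. Fix $\sigma$ with $C\sigma\le\min(\tau,\frac12)$. The linearization in $(\varphi,B)$ has index zero and is injective by the maximum principle, so solvability is open in $t$. It is closed by Theorem \ref{szest} and Schauder estimates. At $t=1$ take $e=\sigma y_1$ and $\kappa=1/B$.
\end{proof}

The a priori estimate used above is the following.

\begin{thm}\label{szest}
(\cite[Theorem 2]{Sz}) Let $\Gamma\subsetneq\R^p$ be an open convex symmetric cone containing the positive orthant. Let $\cF$ be smooth, symmetric and concave on $\Gamma$, with positive partial derivatives, and with $\lim_{t\to\infty}\cF(t\lambda)=\sup_\Gamma\cF$ for $\lambda\in\Gamma$. Let $\chi$ be a smooth real $(1,1)$-form and $q$ a smooth function with $\inf q>\sup_{\partial\Gamma}\cF$. Suppose that for each $x$ the set of $\lambda\in\Gamma$ with $\lambda>\lambda[\chi](x)$ and $\cF(\lambda)=q(x)$ is bounded. Then smooth solutions of $\cF(\lambda[\chi_\varphi])=q$, $\lambda[\chi_\varphi]\in\Gamma$, $\sup\varphi=0$, satisfy an a priori $C^{2,\alpha}$ bound. The bound is uniform over compact families of such $q$.
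\end{thm}

From now on $\chi\in\cK^L(g)$ is closed. The polynomial
\begin{equation*}
J(t)=\avg{P^L(\lambda[\chi]+t)}
\end{equation*}
depends only on the classes of $\chi$ and $g$, and $J,J'>0$ for $t\ge0$. The next lemma shows that a definite margin can be achieved on average with respect to any density. The function $b$ is needed only for Theorem \ref{szek}.

\begin{lem}\label{margin}
Let $f>0$ and $b$ be smooth, with $\avg f=1$ and $0\le b\le\eta$. Let $\tau>0$ and $\eta'=\eta+\tau$. There are a smooth $\varphi$, a continuous function $m$, and a continuous map $\lambda':Y\to\cK^L$ such that $\lambda'\le\lambda[\chi_\varphi]+\eta'$, $\lambda[\chi_\varphi]-m\in\overline{\cK^L}$, and
\begin{equation*}
\avg{mf}\ge\frac{J(\eta')-\eta'J'(\eta')+\avg{b\,DP^L(\lambda')}}{J'(\eta')}-\avg{bf}-\tau.
\end{equation*}
\end{lem}
\begin{proof}
Apply Lemma \ref{pde} to $\chi+bg$. Put $\lambda=\lambda[\chi_\varphi]$ and $\lambda'=\lambda+b+e$, so that $P^L(\lambda')=\kappa f$. Let $\mu=\kappa f/DP^L(\lambda')$ and $m=\mu-b-e$. By Lemma \ref{stab}(3), $\lambda-m=\lambda'-\mu\in\overline{\cK^L}$. We have $DP^L(\lambda')\le DP^L(\lambda+\eta')$, so the Cauchy-Schwarz inequality gives
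\begin{equation*}
\avg{\mu f}=\kappa\Big\langle\frac{f^2}{DP^L(\lambda')}\Big\rangle\ge\frac{\kappa}{\avg{DP^L(\lambda')}}\ge\frac{\kappa}{J'(\eta')}.
\end{equation*}
By convexity on the segment from $\lambda'$ to $\lambda+\eta'$,
\begin{equation*}
\kappa f\ge P^L(\lambda+\eta')-(\eta'-b)DP^L(\lambda+\eta').
\end{equation*}
Taking means gives $\kappa\ge J(\eta')-\eta'J'(\eta')+\avg{b\,DP^L(\lambda')}$.
\end{proof}

A version of Lamari's lemma \cite{La} turns such averages into a pointwise statement.

\begin{lem}\label{dual}
Let $\cS\subset[-\Lambda,\infty)^p$ be closed and monotone, and let $\eps>0$. Suppose that for every smooth $f>0$ with $\avg f=1$ and every $\eps'<\eps$ there are a smooth $\varphi$ and a bounded measurable $m$ with $\lambda[\chi_\varphi]-m\in\cS$ and $\avg{mf}\ge\eps'$. Then there is a quasi-plurisubharmonic $u\not\equiv-\infty$ with $\chi-\eps g+\ddb u\in\cS(g)$ in the viscosity sense.
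\end{lem}
\begin{proof}
Put $\gamma=\chi-\eps g$, and let $H$ be as in (\ref{support}). Let $\Omega$ be a smooth positive $(p-1,p-1)$-form with $\partial\bar\partial\Omega=0$, scaled so that $f=g\wedge\Omega/g^p$ has mean one. Integrating $(\chi_\varphi-mg)\wedge\Omega\ge H(\Omega)g^p$ and letting $\eps'\to\eps$ gives
\begin{equation*}
\int_Y\gamma\wedge\Omega\ge\int_YH(\Omega)g^p.
\end{equation*}
So the open convex set $\{(\Omega,t):\Omega>0,\ t<\int H(\Omega)g^p\}$ does not meet the linear subspace $\{(\Omega,\int\gamma\wedge\Omega):\partial\bar\partial\Omega=0\}$. By the Hahn-Banach theorem, some continuous functional $T(\Omega)-at$ vanishes on the subspace and is positive on the convex set. Letting $t\to-\infty$ gives $a\ge0$, and taking $\Omega=g^{p-1}$ gives $a\ne0$. Normalize $a=1$.

The current $T-\gamma$ annihilates all $\partial\bar\partial$-closed forms. It is therefore closed and cohomologous to zero, and $T=\gamma+\ddb u$ by the $\partial\bar\partial$-lemma. Also $T(\Omega)\ge\int H(\Omega)g^p$ for all $\Omega>0$. By (\ref{support}), $T\ge-\Lambda g$, so we may take $u$ quasi-plurisubharmonic.

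Let $\Omega_0>0$ have constant coefficients in a chart. Test with $\zeta\Omega_0+\delta g^{p-1}$, where $\zeta\ge0$ is a cutoff, and let $\delta\to0$. Since $H$ is concave and homogeneous, we get
\begin{equation*}
(\gamma+\ddb u)\wedge\Omega_0\ge H(\Omega_0)g^p
\end{equation*}
as distributions. If a test function $\phi$ violated this inequality at a touching point, then $u-\phi$ would be strictly subharmonic for the Laplacian defined by $\Omega_0$ near a local maximum. This is impossible. Since $\Omega_0$ is arbitrary, $\gamma+\ddb\phi\in\cS(g)$ at the touching point.
\end{proof}

Taking $b=0$, $\eta=0$ and $\tau\to0$ in Lemma \ref{margin}, we conclude:

\begin{prop}\label{current}
Let $\chi\in\cK^L(g)$ be closed and $0<\eps\le J(0)/J'(0)$. There is a quasi-plurisubharmonic $u\not\equiv-\infty$ with $\chi-\eps g+\ddb u\in\overline{\cK^L}(g)$ in the viscosity sense.
\end{prop}

The version in the introduction is obtained by taking $L$ large and using Lemma \ref{stab}. We now apply this on a subvariety, which may be singular.

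\begin{prop}\label{subvar}
Let $[\theta]$ be nef, and let $V$ have codimension $s<k$.
\begin{enumerate}
\item For every $t>0$, the form $\theta+t\omega$ is $\cK_s$-positive on $(V,W)$ for every analytic $W$ with $V_{\rm sing}\subset W\subsetneq V$.
\item If $I_V(\theta)>0$, there are $\eps_V>0$ and an analytic set $W_V\subsetneq V$ containing $V_{\rm sing}$ such that $\theta-\eps_V\omega$ is $\cK_s$-positive on $(V,W)$ for every analytic $W$ with $W_V\subset W\subsetneq V$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), choose $\varphi_0$ with $\theta_{\varphi_0}+\frac t2\omega\in\cK_0(\omega)$. By (\ref{restr}) we can take $G=V\setminus W$ and $w=\varphi_0+\frac t2\rho_W$ plus a constant.

For (2), put $\iota(t)=I_V(\theta+t\omega)$. Fix $\eps>0$ with $\iota(0)>\eps\iota'(0)$, and then $0<t_0\le\eps/8$ with $\iota(t_0)>\eps\iota'(t_0)$. Choose $\chi_0=\theta_{\varphi_0}+t_0\omega\in\cK_0(\omega)$, and $M>0$ with $\chi_0\le M\omega$.

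Let $\pi:Y\to V$ be a resolution obtained by blowing up smooth centers in $X$. It is an isomorphism over $V\setminus W_0$ for an analytic set $W_0\subsetneq V$ containing $V_{\rm sing}$. Put $g_0=\pi^*\omega$. The manifold $Y$ has a K\"ahler form $h$ with $h=g_0+\ddb\Psi$ off $\pi^{-1}(W_0)$, where $\Psi$ is smooth there and bounded above. For $\eta>0$ put
\begin{equation*}
g=g_0+\eta h,\qquad\chi=\pi^*\chi_0+M\eta h.
\end{equation*}
Then $Mg-\chi=Mg_0-\pi^*\chi_0\ge0$ and $g\ge g_0$. The min-max principle gives, off $\pi^{-1}(W_0)$,
\begin{equation*}
\lambda[\pi^*\chi_0,g_0]\le\lambda[\chi,g]\le(M,\dots,M).
\end{equation*}
By (\ref{restr}) and compactness of the Grassmann bundle of $X$, the left side stays in a compact subset of $\cK_s$. So $\lambda[\chi,g]$ lies, on all of $Y$, in a compact subset of $\cK_s$ that does not depend on $\eta$.

We can therefore fix $L$ so large that $\chi\in\cK^L(g)$ for every $\eta$. The intersection numbers $J(0)\int_Yg^p$ and $J'(0)\int_Yg^p$ tend to $\iota(t_0)$ and $\iota'(t_0)$ as $\eta\to0$ and $L\to\infty$. So after increasing $L$, we can fix $\eta$ so small that
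\begin{equation*}
J(0)>\eps J'(0),\qquad c_1:=(M+rL)\eta\le\eps/8.
\end{equation*}
Apply Proposition \ref{current}, and then Theorem \ref{reg} with $\cS=\overline{\cK^L}$ and $\tau=\eps/2$. We obtain $E\subset Y$ and functions $w$ with
\begin{equation*}
\beta:=\chi-\tfrac\eps2g+\ddb w\in\overline{\cK^L}(g).
\end{equation*}
Since $\beta\ge-rLg$, Lemma \ref{metric}(1) gives $\beta+rL\eta h\in\overline{\cK_s}(g_0)$ off $\pi^{-1}(W_0)$. There we also have
\begin{equation*}
\beta+rL\eta h\le\pi^*\theta+\big(t_0+c_1-\tfrac\eps2\big)g_0+\ddb(w+\pi^*\varphi_0+c_1\Psi),
\end{equation*}
and $t_0+c_1-\frac\eps2\le-\frac\eps4$.

Put $W_V=W_0\cup\pi(E)$ and $\eps_V=\eps/8$. For $W\supset W_V$ let $\rho=\pi^*\varphi_0+c_1\Psi+\frac\eps{16}\pi^*\rho_W$. Identifying $V\setminus W$ with its preimage, we get
\begin{equation*}
\theta-\eps_V\omega+\ddb(w+\rho)\in\cK_s(\omega)
\end{equation*}
on the part of the domain of $w$ that lies over $V\setminus W$. The function $\rho$ does not depend on $w$, is bounded above, and tends to $-\infty$ along $\pi^{-1}(W)$. Given $F$ and $N$, let $A=-\min_F\rho$, and choose $w$ by Theorem \ref{reg} for $F$ and $N+|A|+|\sup\rho|$. Then $w+\rho+A$ satisfies Definition \ref{posdef}.
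\end{proof}

The induction on dimension is contained in the next statement. Its conditions concern all $n$ eigenvalues, at the points of an analytic set.

\begin{prop}\label{induct}
Let $[\theta]$ be nef and let $S\subset X$ be an analytic set. There are a finite union $Z_S\subset S$ of null subvarieties and $\eps>0$ with the following property. For every $t>0$ and every compact $K\subset S\setminus Z_S$ there is $\varphi\in C^\infty(X)$ with
\begin{equation}\label{goal}
\theta_\varphi+t\omega\in\cK_0(\omega)\ \text{ on }S,\qquad\theta_\varphi-\eps\omega\in\cK_0(\omega)\ \text{ on }K.
\end{equation}
\end{prop}
\begin{proof}
The empty set is trivial. Let $S$ have dimension $p=n-s$, with $p$-dimensional components $V_i$. Let $W$ be the union of $S_{\rm sing}$, the components of lower dimension, and, if $s<k$, the sets $W_{V_i}$ for those $V_i$ that are not null. Then $\dim W<p$, so $Z_W$ and $\eps_W$ exist by induction. Let $Z_S$ be the union of $Z_W$ and the null $V_i$. Let $\eps$ be the least of $\eps_W$ and the numbers $\eps_{V_i}$.

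Given $t$ and $K$, the induction hypothesis gives $\psi\in C^\infty(X)$ for $W$, $t$ and $K\cap W$. Since $\cK_0$ is open and $K$ is compact, $W$ has a neighborhood $U$ with
\begin{equation*}
\theta_\psi+t\omega\in\cK_0(\omega)\ \text{ on }U,\qquad\theta_\psi-\eps\omega\in\cK_0(\omega)\ \text{ on }K\cap U.
\end{equation*}
We claim that there is a smooth function $\varphi_1$ on the manifold $S\setminus W$, equal to $\psi$ outside a compact subset, such that for the restricted forms
\begin{equation}\label{tang}
\theta_{\varphi_1}+t\omega\in\cK_s(\omega)\ \text{ on }S\setminus W,\qquad\theta_{\varphi_1}-\eps\omega\in\cK_s(\omega)\ \text{ on }K\setminus W.
\end{equation}
If $s\ge k$, take $\varphi_1=\psi$. Otherwise we work on each of the disjoint sets $V_i\setminus W$. Put $\beta=\theta+t\omega$ if $V_i$ is null, and $\beta=\theta-\eps\omega$ if it is not. By Proposition \ref{subvar}, $\beta$ is $\cK_s$-positive on $(V_i,W\cap V_i)$. Apply Lemma \ref{glue}. Using (\ref{restr}) and $\beta'=\theta+t\omega$, we get the first condition in (\ref{tang}). The set $K$ does not meet the null components, so $\beta'=\theta-\eps\omega$ gives the second.

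Extend $\varphi_1-\psi$ to a smooth function with compact support in $X\setminus W$. This extends $\varphi_1$ to $X$, with $\varphi_1=\psi$ near $W$. Let $\varrho=\sum_j\zeta_j\sum_i|f_{ji}|^2$, where $\zeta_j$ is a partition of unity and the $f_{ji}$ generate the ideal of $S$ near the support of $\zeta_j$. At points of $S$ we have $\ddb\varrho\ge0$, and at regular points its kernel is the tangent space of $S$.

Take $\varphi=\varphi_1+A\varrho$. At points of $S$ near $W$, (\ref{goal}) holds for all $A\ge0$. The remaining points of $S$ and of $K$ form compact subsets of $S\setminus W$. There (\ref{goal}) holds for large $A$, by (\ref{tang}), (\ref{ext}) and the openness of $\cK_0$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}
(of Theorem \ref{main}) Proposition \ref{induct} with $S=X$ gives (1), with $Z_X$ in place of $Z$. Let $V\not\subset Z_X$ have codimension $s<k$. For $\mu\in\cK_s$, all terms in the Taylor expansion of $P_s(\mu+\eps)$ are nonnegative, and the last one is $\binom{n-s}{k-s}\eps^{k-s}$. So (1) and (\ref{restr}) give
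\begin{equation*}
I_V(\theta+t\omega)\ge\eps^{k-s}\int_{V\cap K}\omega^{n-s}.
\end{equation*}
Let $t\to0$ and let $K$ exhaust $X\setminus Z_X$. This proves (2) for $Z_X$. In particular every null subvariety lies in $Z_X$, so $Z=Z_X$.

In the last assertion, necessity follows from (\ref{restr}). For sufficiency, let $t_*$ be the infimum of those $t\ge0$ for which $[\theta+t\omega]$ contains a form in $\cK_0(\omega)$. It is finite. The class $[\theta+t_*\omega]$ is nef and has no null subvariety. By (1) with $K=X$, the class $[\theta+(t_*-\eps)\omega]$ contains a form in $\cK_0(\omega)$. Hence $t_*=0$, and $[\theta]$ contains such a form.
\end{proof}

\begin{proof}
(of Corollary \ref{kpos}) Take all $a_j=0$. The stated inequalities are necessary by (\ref{restr}). If they hold, then the polynomial $I_V(\theta+t\omega)$ has positive coefficients, and Theorem \ref{main} applies.
\end{proof}

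\begin{proof}
(of Theorem \ref{szek}) Take $P_0=\sigma_k-a\sigma_l$ with $a=\binom nk/\big(c\binom nl\big)$. Then (\ref{quot}) reads $P_0=0$, and $I_X(\theta)=0$. For $1\le s\le l$, the integral (\ref{num}) is a positive multiple of $I_V(\theta)$. For $l<s<k$ we have $I_V(\theta)>0$, because $\theta$ is $k$-positive. Let
\begin{equation*}
\cC=\{\lambda\in\Gamma_k:\partial_iP_0(\lambda)>0\text{ for all }i\}.
\end{equation*}
This is the set of $\lambda\in\Gamma_k$ that lie in $\cK_1$ after any one coordinate is deleted, so it is open and monotone. A $k$-positive form satisfies (\ref{cone}) exactly when it lies in $\cC(\omega)$.

Since $\sigma_l/\sigma_k$ has negative partial derivatives on $\Gamma_k$, every $\lambda\in\Gamma_k$ with $P_0(\lambda)\ge0$ lies in $\cC$. On $\cK_0$, Maclaurin's inequality and $\sigma_k>a\sigma_l$ give a positive lower bound for $\sigma_k$. Hence
\begin{equation}\label{closure}
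\overline{\cK_0}\subset\cC.
\end{equation}
A solution of (\ref{quot}) lies in $\cC(\omega)$. By interlacing it restricts to $\cK_s(\omega)$ on subspaces of codimension $s\ge1$, which gives (\ref{num}). Conversely, assume (\ref{num}). By the theorem of \cite{Sz} quoted in the introduction, it suffices to find a form in $[\theta]$ that lies in $\cC(\omega)$.

First we show that $[\theta]$ is nef. Write $\cK_0^{a'}$ for the set defined with $a'$ in place of $a$. Let $a_*$ be the supremum of those $a'\in(0,a]$ for which $[\theta]$ contains a form $\chi\in\cK_0^{a'}(\omega)$. For small $a'$ we can take $\chi=\theta$. Given such $a'$ and $\chi$, put $\mu=(a_*/a')^{1/(k-l)}\ge1$. Then $\mu\chi\in\cK_0^{a_*}(\omega)$. If $\theta\le C\omega$, the form
\begin{equation*}
\mu\chi+(\mu-1)(C\omega-\theta)\in[\theta+(\mu-1)C\omega]
\end{equation*}
also lies in $\cK_0^{a_*}(\omega)$. Letting $a'\to a_*$ shows that $[\theta]$ is nef for $a_*$. If $a_*<a$, then no subvariety, $X$ included, is null for $a_*$. Theorem \ref{main} and openness in $a'$ then contradict the definition of $a_*$. So $a_*=a$.

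Next we find a singular solution for $\cC$. We work with $(Y,g)=(X,\omega)$ and $s=0$, and give $X$ total volume one. For $0<t_0\le1$ choose $\chi\in[\theta+t_0\omega]$ in $\cK_0(\omega)$, and take $L$ so large that $\chi\in\cK^L(\omega)$. The following positive constants do not depend on $t_0$, $\chi$ or $L$:
\begin{itemize}
\item $C_0=\avg{\sigma_1(\lambda[\theta]+3)}$, and a bound $C_1$ for $|J'|$ and $|J''|$ on $[0,2]$;
\item $c_1=\frac12\min\{DP_0(\lambda):\lambda\in\overline{\cK_0},\ |\lambda|\le4C_0\}$, which is positive by (\ref{closure});
\item $\eta=\min(1,c_1/(8C_1))$, $\delta_0=c_1/(16C_1)$ and $R=6C_0/\delta_0$;
\item a number $m_0\le1$ with $\lambda-m_0\in\cC$ for all $\lambda\in\overline{\cK_0}$ with $|\lambda|\le R$.
\end{itemize}
Increase $L$ so that $DP^L\ge c_1$ on $\overline{\cK_0}\cap\{|\lambda|\le4C_0\}$. Put $\Lambda=\max(rL,R+1)$ and $\cS=\overline{\cC}\cap[-\Lambda,\infty)^n$, so that $\overline{\cK^L}\subset\cS$. We verify the hypothesis of Lemma \ref{dual} with
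\begin{equation*}
\eps=\delta_0\min(\eta,m_0/2).
\end{equation*}
Since $k\ge2$, we have $|\lambda|\le\sigma_1(\lambda)$ on $\cK_0$. Let $f>0$ have mean one. There are two cases.

\emph{Case 1:} $\avg{f1_{\{f\le3\}}}>\delta_0$. The set $\{|\lambda[\chi]|>R\}$ has volume at most $C_0/R=\delta_0/6$. So $f$ has integral at least $\delta_0/2$ over its complement. Take $\varphi=0$, and let $m=m_0$ on this complement and $m=0$ elsewhere. Then $\lambda[\chi]-m\in\cS$ and $\avg{mf}\ge m_0\delta_0/2$.

\emph{Case 2:} $\avg{f1_{\{f\le3\}}}\le\delta_0$. Choose a smooth $b$ with $0\le b\le\eta$, $b=\eta$ on $\{f\le2\}$ and $b=0$ on $\{f\ge3\}$. Then $\avg{bf}\le\eta\delta_0$. Apply Lemma \ref{margin} with $\tau$ small. The set $\{f\le2\}$ has volume at least $1/2$, and $\{|\lambda'|>4C_0\}$ has volume at most $1/4$. Hence $\avg{b\,DP^L(\lambda')}\ge\eta c_1/4$. By Taylor's formula and $J(0)>0$, we have $J(\eta')-\eta'J'(\eta')\ge-C_1\eta^2\ge-\eta c_1/8$. Therefore
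\begin{equation*}
\avg{mf}\ge\frac{\eta c_1}{8C_1}-\eta\delta_0-\tau=\eta\delta_0-\tau.
\end{equation*}

So Lemma \ref{dual} applies, with $\eps$ independent of $t_0$. Take $t_0\le\eps/4$, and apply Theorem \ref{reg} with $\tau=\eps/4$. We obtain a proper analytic set $E\subset X$ and functions $w$ as in that theorem. After the potential of $\chi$ is added to them, they satisfy $\theta-\frac\eps2\omega+\ddb w\in\overline{\cC}(\omega)$. Adding $\frac\eps4\rho_E$ and a constant, as at the end of the proof of Proposition \ref{subvar}, shows that $\theta$ is $\cC$-positive on $(X,E)$.

No subvariety of $E$ is null. Proposition \ref{induct} with $S=K=E$ therefore gives $\psi\in C^\infty(X)$ with $\theta_\psi\in\cK_0(\omega)\subset\cC(\omega)$ on a neighborhood $U$ of $E$. Lemma \ref{glue}, with $\beta=\beta'=\theta$, now gives $\varphi\in C^\infty(X)$ with $\theta_\varphi\in\cC(\omega)$ on all of $X$.
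\end{proof}

\end{document}
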